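# The regularity threshold for CR maps into spheres, and a $C^k$ Nash embedding theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forstnerič and Mir proved that CR maps of class $C^{N-n+1}$ from real-analytic strongly pseudoconvex hypersurfaces of $\mathbb C^n$ into the unit sphere of $\mathbb C^N$ are real-analytic. We show that the number of derivatives really needed is of order $N^{1/(n-1)}$, up to a factor $\log N$. In particular, for every $k$ there are non-rational proper holomorphic maps between balls that are $C^k$ up to the boundary. We also prove that every smoothly bounded strongly pseudoconvex domain embeds properly into a ball by a holomorphic map that is $C^k$ up to the boundary.

## 1. Introduction

Throughout, $N>n\ge2$ and $d=n-1$. The unit ball of $\mathbb C^n$ is $\mathbb B^n$.

### Known results

Let $k(n,N)$ be the least integer $k$ such that every proper holomorphic map $\mathbb B^n\to\mathbb B^N$ that is $C^k$ up to the boundary is rational.

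Forstnerič [F2] proved that $k(n,N)\le N-n+1$. Mir [M] proved that a CR map $M\to\partial\mathbb B^N$ of class $C^{N-n+1}$ extends holomorphically near every point, for $M$ as in Theorem A below. Less regularity is known to suffice in low codimension. Huang [H1, H2] showed that $k(n,N)\le2$ for $N\le 2n-1$, and Huang, Ji and Xu [HJX] showed that $k(n,N)\le3$ for $N\le n(n+1)/2$.

In the other direction, non-rational maps that are continuous up to the boundary exist, by work of Løw, Forstnerič, Dor and Hakim [L, F1, D, Ha]. Dor's examples give $k(n,N)\ge1$. Stensønes [S] reached Hölder exponents below $1/6$.

Mir [M] asks whether the order $N-n+1$ is optimal. Behind this lies the long-standing question whether some fixed regularity, independent of the codimension, forces rationality (see [H1, HJX]). To my knowledge no non-rational $C^1$ example was known in any codimension.

### New results

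**Theorem A.** *Let $M\subset\mathbb C^n$ be a connected real-analytic hypersurface that contains no complex hypersurface and has a strongly pseudoconvex point. If*
$$N\le\binom{m+n-1}{n-1},$$
*then every CR map $f:M\to\partial\mathbb B^N$ of class $C^m$ extends holomorphically to a neighborhood of $M$.*

For $n=2$ this is Mir's condition. For $n\ge3$ it is far weaker: for instance, $C^2$ suffices whenever $N\le n(n+1)/2$.

**Theorem B.** *For every $k\ge2$ there are $N\le C_n(k\log k)^{n-1}$ and a proper holomorphic embedding $\mathbb B^n\to\mathbb B^N$ that is $C^k$ on $\overline{\mathbb B^n}$ but is not $C^\infty$ up to the boundary near any boundary point. In particular it is not rational.*

So no fixed finite regularity suffices. Together with [F2] and [D], the two theorems determine the threshold up to a logarithm.

**Corollary.** *There is $c_n>0$ such that for all $N>n$,*
$$c_n\,\frac{N^{1/(n-1)}}{\log N}\ \le\ k(n,N)\ \le\ \big((n-1)!\,N\big)^{1/(n-1)}.$$

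The last theorem concerns the CR analogue of Nash's embedding problem. Every bounded strongly pseudoconvex domain embeds properly in a ball, continuously up to the boundary [F1, L]. However, Forstnerič [F1] found such domains, with real-analytic boundary, that have no proper map into any ball that is $C^\infty$ up to the boundary; see also Faran [Fa]. Smooth embeddings do exist after a small perturbation of the domain [HHL]. We show that finitely smooth embeddings always exist.

**Theorem C.** *For all $n\ge2$ and $k\ge1$ there is $N=N(n,k)$ such that every bounded strongly pseudoconvex domain $\Omega\subset\mathbb C^n$ with $C^\infty$ boundary admits a proper holomorphic map into $\mathbb B^N$ that extends to a $C^k$ embedding of $\overline\Omega$.*

By Theorem A and Forstnerič's examples, $N(n,k)$ must grow at least like $k^{n-1}$. I do not know whether the logarithm in Theorem B can be removed.

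### Method

Theorem A rests on one observation. A single linear relation among the tangential derivatives of $f$, combined with the usual reflection identities, already gives an elliptic system.

Theorems B and C are proved by iterations in the spirit of Nash [N]. Løw and Forstnerič add peak functions in directions orthogonal to the current map. We use directions orthogonal to a high-order jet of the map, and we match the defect to high order. Lemma 3.4 uses Källén's idea [K] of absorbing errors by a finite inner iteration.

Sections 2, 3 and 4 are independent, and each has its own notation.

## 2. Proof of Theorem A

We prove that $f$ is $C^\infty$ on some nonempty open set of strongly pseudoconvex points. This suffices, for the following reason.

By [M], $f$ then extends holomorphically near that set. Shafikov and Verma [SV, Theorem 1.1], extending a theorem of Pinchuk, proved that a holomorphic germ sending a real-analytic minimal hypersurface into a compact strongly pseudoconvex real-algebraic hypersurface continues holomorphically along every CR curve in the source. Our $M$ is connected and minimal, so any two points are joined by a chain of CR curves. By unique continuation for CR functions on $M$, the continued germs agree with $f$.

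### 2.1 Two identities

Near a strongly pseudoconvex point choose coordinates $Z=(z,w)\in\mathbb C^d\times\mathbb C$ with
$$M=\{\operatorname{Im}w=\phi(z,\bar z,\operatorname{Re}w)\},\qquad \phi=|z|^2+O(3).$$
Write $w=\tau+i\phi(z,\bar z,\tau)$ with $\tau=t+iy$. Then $y$ is comparable to the signed distance to $M$. We extend real-analytic functions on $M$ holomorphically in $\tau$, or equivalently in $w$, for fixed $z$. By Lewy's theorem, $f$ extends locally to a holomorphic map $F$ on $y>0$, of class $C^m$ up to $M$.

Let $L_j=\partial_{z_j}+b_j\partial_w$ be the tangent $(1,0)$ fields. Since the Levi form is nondegenerate, there are real-analytic tangent $(0,1)$ fields $\Lambda_j$ with $\Lambda_jb_l=\delta_{jl}$.

Let $G=(\partial^\gamma F)_{|\gamma|\le m}$ be the holomorphic $m$-jet of $F$. For $|\alpha|\le m$ write
$$V_\alpha:=L^\alpha F=\ell_\alpha(Z,G),$$
where $\ell_\alpha$ is linear in $G$ with real-analytic coefficients. Each $V_\alpha$ extends holomorphically in $\tau$ to $y>0$. Differentiating $|F|^2=1$ gives
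$$\langle F,V_\alpha\rangle=\delta_{\alpha0}\quad\text{on }M.\tag{2.1}$$

For $x=(z_x,w_x)\in M$ and $v\in\mathbb C^N$, let $\mathbf n_x(v)$ be the $m$-jet at $x$ of $v\,(w-w_x-b(x)\cdot(z-z_x))^m/m!$. Then
$$\ell_\alpha(Z,\mathbf n_x(v))=\begin{cases}(b(Z)-b(x))^\alpha v,&|\alpha|=m,\\0,&|\alpha|<m.\end{cases}\tag{2.2}$$

There are $\binom{m+d}{d}\ge N$ vectors $V_\alpha$. So on some open subset of $M$, they either span $\mathbb C^N$ everywhere or are linearly dependent everywhere. Replace $m$ by the least integer with this property. Then $m\ge1$. After shrinking the open set, $E=\operatorname{span}\{V_\alpha:|\alpha|\le m\}$ has a basis $\{V_\alpha\}_{\alpha\in I}$, where $I$ contains every $\alpha$ with $|\alpha|<m$. We work on this open set from now on.

Suppose $E\neq\mathbb C^N$. Then there is $\beta\notin I$ with $|\beta|=m$. Define
$$\Phi(Z,G)=\Lambda^\beta\Big(\ell_\beta(Z,G)\wedge\bigwedge_{\alpha\in I}\ell_\alpha(Z,G)\Big),$$
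where $\Lambda^\beta$ acts only on $Z$. The wedge product vanishes on $M$ when $G=G(Z)$, and polynomials in $G(Z)$ are continuous CR functions. Hence
$$\Phi(Z,G(Z))=0\tag{2.3}$$
on $M$, and also for $y>0$ by boundary uniqueness in $\tau$.

For $|\alpha|=m$, the function $(b-b(x))^\alpha$ vanishes to order $m$ at $x$, and $\Lambda^\beta(b-b(x))^\alpha=\beta!\,\delta_{\alpha\beta}$. So by (2.2), the derivative of $\Phi$ in $G$ satisfies
$$\Phi_G(x,G(x))\,\mathbf n_x(v)=\beta!\;v\wedge\bigwedge_{\alpha\in I}V_\alpha(x).\tag{2.4}$$
The norm of the right side is comparable to $\operatorname{dist}(v,E(x))$.

### 2.2 The bootstrap

Let $H(\sigma)$ be the statement that, locally uniformly,
$$|\partial^jG|\le C_j(1+y^{\sigma-j})\quad\text{for all }j\ge0.$$
Here $\partial^j$ denotes any holomorphic derivative of order $j$. Cauchy's estimates give $H(0)$. Fix an irrational $\eta\in(0,\frac12)$. We show that $H(\sigma)$ implies $H(\sigma+\eta)$ for $\sigma=0,\eta,2\eta,\dots$. This makes $F$ smooth up to the boundary.

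For the point $Z$ with parameters $(z,t+iy)$, let $x\in M$ have parameters $(z,t)$. Put
$$j=\lfloor\sigma+\eta\rfloor+1,\qquad Y=y^{\sigma+\eta-j}\ge1,\qquad v=\partial_w^{m+j}F(Z).$$
It is enough to prove $\partial^jG=O(Y)$. Higher derivatives then follow by Cauchy's estimates, and lower ones by integration. Derivatives of $G$ of order less than $j$ are already $O(Y)$.

**Step 1: tangential derivatives.** Let $X_l=\partial_{z_l}+b_l(x)\partial_w$, with frozen coefficients. Consider the disc of radius $c\sqrt{y'}$ in the direction $X_l$, centered at the point with parameters $(z,t+iy')$. Its distance from $M$ is comparable to $y'$. So $X_l\partial^jG=O(y'^{\,\sigma-j-1/2})$ at the center. Integrating in $y'$ from $y$ to a fixed height gives $X_l\partial^{j-1}G(Z)=O(Y)$. Consequently
$$\partial_w^jG(Z)=\mathbf n_x(v)+O(Y),\tag{2.5}$$
and it remains to prove $v=O(Y)$.

**Step 2: the component of $v$ orthogonal to $E$.** Suppose $E\ne\mathbb C^N$, and differentiate (2.3) $j$ times in $w$. This expresses $\Phi_G\,\partial_w^jG$ as a sum of bounded multiples of products $\prod_a\partial_w^{j_a}G$, with $1\le j_a<j$ and $\sum j_a\le j$.

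If $\sigma=0$, then $j=1$ and the products are empty. If $\sigma\ge\eta$, each product is $O(1+y^{\sigma-j+1}+y^{2\sigma-j})=O(Y)$. By (2.4), (2.5) and the continuity of $G$,
$$\operatorname{dist}(v,E(x))\le o(1)|v|+O(Y)\qquad(y\to0).\tag{2.6}$$
If $E=\mathbb C^N$, this holds trivially.

**Step 3: the component of $v$ in $E$.** First, $\partial_wV_\alpha=O(y^{\eta-1})$. For $\sigma\ge\eta$ this follows from $H(\sigma)$. For $\sigma=0$, (2.2) and (2.5) give $\partial_wV_\alpha=O(y|v|+Y)$, and $v=O(1/y)$. By the Hardy–Littlewood lemma, $V_\alpha$ is $\eta$-Hölder in $t$, uniformly in $z$.

Fix $z$ and regard $F$ as a function $g(\tau)$. It is of class $C^{m+\sigma}$ up to the real axis. Let $P$ be its Taylor polynomial of degree $m+\lfloor\sigma\rfloor$ at $t$, and let $l=m+j>\deg P$. Cauchy's formula on an upper half-disc of fixed radius $c$ gives
$$g^{(l)}(\tau)=\frac{l!}{2\pi i}\int_{t-c}^{t+c}\frac{g(s)-P(s)}{(s-\tau)^{l+1}}\,ds+O(1).$$
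By (2.1),
$$\langle g(s)-P(s),V_\alpha(s)\rangle=\delta_{\alpha0}-\langle P(s),V_\alpha(s)\rangle.$$
The right side extends boundedly and holomorphically to the *lower* half-disc. So its integral against $(s-\tau)^{-l-1}$ is $O(1)$. Subtracting, we get
$$|\langle g^{(l)}(\tau),V_\alpha(t)\rangle|\le C+C\int_{t-c}^{t+c}\frac{|s-t|^{m+\sigma+\eta}}{|s-\tau|^{l+1}}\,ds=O(Y).$$
Since $g^{(l)}=(\partial w/\partial\tau)^lv+O(Y)$, the projection of $v$ onto $E(x)$ is $O(Y)$. With (2.6), this gives $v=O(Y)$. Theorem A is proved. ∎

## 3. Proof of Theorem B

We construct a map on the Heisenberg group and then transfer it to the ball.

### 3.1 Notation

Let $h(z,w)=\operatorname{Im}w-\frac12|\operatorname{Im}z|^2$ on $\mathbb C^d\times\mathbb C$. For a complex vector $y$, write $y^2=\sum y_j^2$. Parametrize $\{h=0\}$ by $\mathbb H=\mathbb R^{2d+1}$ through
$$X=(x,y,t)\mapsto Z(X)=(x+iy,\ t+iy^2/2).$$
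The group law is $(x,y,t)(x',y',t')=(x+x',y+y',t+t'+y\cdot x')$. Left translation by $X\in\mathbb H$ extends to the affine map
$$g_X(z,w)=(z+x+iy,\ w+y\cdot z+t+iy^2/2),$$
which preserves $h$. The dilation $\delta_\lambda$ multiplies $x,y,z$ by $\lambda$ and $t,w$ by $\lambda^2$.

We also allow $X\in\mathbb C^{2d+1}$. Functions of $Z$ are regarded as functions of $X$ through $Z(X)$. Put
$$B_\ell=\{X\in\mathbb C^{2d+1}:|x|,|y|<\ell,\ |t|<\ell^2\},\qquad \mathbb H_\ell=\mathbb H\cdot B_\ell.$$
Then $B_\ell B_{\ell'}\subset B_{\ell+\ell'}$.

For a holomorphic matrix function $f$, let $\|f\|_\ell$ be the supremum of its operator norm on $\mathbb H_\ell$, and $\|f\|_0$ the supremum on $\mathbb H$. Put $f^*(X)=f(\bar X)^*$, which is again holomorphic. We use two inequalities:
$$|f(XY)-f(X)|\le2(\ell/\ell')\|f\|_{\ell'}\qquad(X\in\mathbb H,\ Y\in B_\ell,\ \ell\le\ell'),\tag{3.1}$$
$$\|f\|_1\le\|f\|_0^{\vartheta}\,\|f\|_2^{1-\vartheta}.\tag{3.2}$$
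The first is the Schwarz lemma for $\lambda\mapsto f(X\delta_\lambda Y)$. The second holds with an absolute $\vartheta\in(0,1)$. It is the two-constants theorem for $\lambda\mapsto f(X(\operatorname{Re}Y+\lambda\operatorname{Im}Y))$ on the upper half-disc of radius $3/2$.

Let $\gamma(\eta)=(-i\eta,\eta,-i\eta^2/2)$ and $\bar\gamma(\eta)=(i\eta,\eta,i\eta^2/2)$ for $\eta\in\mathbb C^d$. Both are homomorphisms, and $Z(X\gamma(\eta))=Z(X)$. Define
$$\bar L^\alpha f(X)=\partial_\eta^\alpha f(X\gamma(\eta))|_{\eta=0},\qquad L^\alpha f(X)=\partial_\eta^\alpha f(X\bar\gamma(\eta))|_{\eta=0}.$$
Then $(L^\alpha f)^*=\bar L^\alpha f^*$.

**Parameters.** Let $Q$ be a large odd integer, and set
$$R=Q^A,\qquad r=R^{1/4},\qquad D=\Big\lfloor\frac{Q}{200\log R}\Big\rfloor,\qquad \epsilon=R^{-\sigma},$$
where $\sigma$ is the largest element of $\mathbb Z+\frac12$ with $\sigma\le\vartheta D/21$.

In §§3.1–3.4, the constants $C,c$ and those implied by $O(\cdot)$ depend only on $d$, and not on $A$. We fix $A=A(d)$ so large that each of the finitely many powers $Q^C$ below is at most $R^{1/100}$. We then take $Q\ge Q_0(d)$. Note that $Q^D\le R^D\le e^{Q/200}$.

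For a vector-valued function $f$, let $Jf$ be the matrix with columns
$$L^\alpha f\big/\sqrt{2^{|\alpha|}\alpha!},\qquad|\alpha|\le D.$$
It has at most $Q^d$ columns.

### 3.2 Theta functions

Let $\kappa=Q^{-1/2}$. For $p\in\kappa\mathbb Z^d$ put
$$e_p=\exp(iw-ip\cdot z-p^2/2),\qquad\text{so that}\quad|e_p|=\exp(-h-|\operatorname{Im}z-p|^2/2).$$
Index the standard basis of $\mathbb C^{Q^d}$ by $(\mathbb Z/Q)^d$. Let $v_p$ be the basis vector with index $p/\kappa \bmod Q$. Define
$$\Theta^\alpha=(\pi Q)^{-d/4}\sum_p(p-y)^\alpha e_pv_p,\qquad\Theta=\Theta^0.$$
The map $\Theta$ is entire on $\mathbb C^n$, and $|\Theta|\le Q^de^{-h}$.

**Lemma 3.1.** *For $|\alpha|,|\beta|\le D$ there are linear maps $T_{\alpha\beta}$ on $Q^d\times Q^d$ matrices, with $T_{00}=\mathrm{id}$ and $\|T_{\alpha\beta}\|\le Q^{C+|\alpha|+|\beta|}$, such that on $\mathbb H$*
$$|(\Theta^\beta)^*S\,\Theta^\alpha-\Theta^*T_{\alpha\beta}(S)\,\Theta|\le e^{-Q/30}|S|$$
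*for every matrix $S$. Moreover, $\|(J\Theta)^*J\Theta-I\|_0\le e^{-Q/30}$. In particular $\big||\Theta|^2-1\big|\le e^{-Q/30}$ on $\mathbb H$.*

*Proof.* Let $\theta^\alpha_j$ be the components of $\Theta^\alpha$. For $m,l\in\mathbb Z^d$ write $\mu=\kappa m$ and $\xi=2\pi\kappa l$. On $\mathbb H$,
$$e_p\bar e_{p-\mu}=\exp\big(-i\mu\cdot x-\mu^2/4-(p-y-\mu/2)^2\big).$$
Poisson summation over $p\in\kappa j+\sqrt Q\,\mathbb Z^d$ gives
$$\theta^\alpha_j\overline{\theta^\beta_{j'}}=Q^{-d}\sum_{m\equiv j-j'}\ \sum_{l}P_{\alpha\beta}(m,l)\,e^{2\pi ij\cdot l/Q}\,W_{m,l},\tag{3.3}$$
where
$$W_{m,l}=\exp\big(-(\mu^2+\xi^2)/4-i\mu\cdot x-i\xi\cdot(y+\mu/2)\big),$$
$$P_{\alpha\beta}(m,l)=\pi^{-d/2}\int_{\mathbb R^d}\Big(\eta+\frac{\mu-i\xi}2\Big)^\alpha\Big(\eta-\frac{\mu+i\xi}2\Big)^\beta e^{-\eta^2}d\eta .$$
We have $|P_{\alpha\beta}|\le\big(C(\sqrt Q+|\mu|+|\xi|)\big)^{|\alpha|+|\beta|}$.

Let $\mathcal I=\mathbb Z^d\cap(-Q/2,Q/2)^d$. For $(m,l)\notin\mathcal I^2$ we have $\mu^2+\xi^2\ge Q/4$. These terms therefore contribute $O(e^{-Q/18})$ to (3.3). Since $P_{00}=1$, finite Fourier inversion gives
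$$W_{m,l}=\sum_je^{-2\pi ij\cdot l/Q}\,\theta^0_j\overline{\theta^0_{j-m}}+O(Q^de^{-Q/18}),\qquad(m,l)\in\mathcal I^2.$$
Substituting this into (3.3) defines $T_{\alpha\beta}$. The bounds follow because $|P_{\alpha\beta}|\le Q^{|\alpha|+|\beta|}$ on $\mathcal I^2$.

Summing (3.3) over $j=j'$ gives
$$(\Theta^\beta)^*\Theta^\alpha=\pi^{-d/2}\int\eta^{\alpha+\beta}e^{-\eta^2}d\eta+O(Q^de^{-Q/18}).$$
Also $e_p(X\bar\gamma(\eta))=e_p(X)e^{2\eta\cdot(p-y)-\eta^2}$. So $L^\alpha e_p/e_p$ is the Hermite polynomial of index $\alpha$ at $p-y$. The absolute values of its coefficients sum to at most $Q^{|\alpha|}$. The orthogonality relations for Hermite polynomials now give the estimate for $J\Theta$. ∎

### 3.3 Frames and amplitudes

Call an entire matrix function $\mathcal J$ on $\mathbb C^{2d+1}$, with $N$ rows and at most $Q^d$ columns, *admissible* if
$$\|\mathcal J^*\mathcal J-I\|_0\le R^{-1/8},\qquad\|\mathcal J\|_{R/Q}\le R^{1/100},\qquad\|\mathcal J\|_\ell\le e^{Q(1+\ell^2/R^2)}\ \text{ for all }\ell.$$
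By (3.1), such a $\mathcal J$ varies by at most $R^{-1/3}$ on each set $XB_{\sqrt R}$, $X\in\mathbb H$. So on $\mathbb H_{\sqrt R}$ the determinant $\Delta=\det\mathcal J^*\mathcal J$ satisfies $|\Delta-1|\le\frac12$, and
$$\Pi=I-\mathcal J(\mathcal J^*\mathcal J)^{-1}\mathcal J^*$$
is holomorphic. By Cramer's rule, $\mathcal P=\Delta\Pi$ is entire, and
$$\mathcal J^*\mathcal P=0,\qquad\|\mathcal P\|_\ell\le\exp\big(Q^C(1+\ell^2/R^2)\big).\tag{3.4}$$

**Lemma 3.2.** *There is an integer $C_1=C_1(d)$ with the following property. If $N=C_1Q^d$ and $\mathcal J$ is admissible, then there is a holomorphic $N\times Q^d$ matrix function $\nu$ on $\mathbb H_r$ with $\nu^*\nu=I$, $\mathcal J^*\nu=0$ and $\|\nu\|_r\le2$.*

*Proof.* Let $\lambda=R^{1/3}$. Let $\{X_j\}$ be a maximal $\lambda$-separated subset of $\mathbb H$ for a left-invariant homogeneous metric. Put
$$\chi(X)=\big(1+(x^2)^2+(y^2)^2+t^2\big)^{-d-1},\qquad\chi_j(X)=\chi\big(\delta_{1/\lambda}(X_j^{-1}X)\big).$$
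At each $X\in\mathbb H$ we have $\sum\chi_j\le C$ and $\sum\chi_j^2\ge c$. The points $X_j$ farther than $K\lambda$ from $X$ contribute at most $C/K$ to these sums. Also $\chi_j(XY)=\chi_j(X)(1+O(R^{-1/12}))$ for $Y\in B_r$.

Choose isometries $U_j:\mathbb C^{Q^d}\to\mathbb C^N$ one at a time. Take the range of $U_j$ orthogonal to the columns of $\mathcal J(X_j)$, and to the ranges already chosen at points within $2K\lambda$ of $X_j$. This is possible if $C_1$ is large in terms of $K$ and $d$.

Put $\tilde\nu=\Pi\sum\chi_jU_j$. On $\mathbb H$,
$$\tilde\nu^*\tilde\nu=\Big(\sum\chi_j^2\Big)I+O(K^{-1}+R^{-1/3}).$$
For a large $K=K(d)$, this lies between $cI$ and $CI$. Moreover $\tilde\nu(XY)=\tilde\nu(X)+O(R^{-1/12})$ for $Y\in B_r$. So $\nu=\tilde\nu(\tilde\nu^*\tilde\nu)^{-1/2}$ has the required properties. ∎

From now on $N=C_1Q^d$. The next lemma is Bernstein's classical approximation by functions of exponential type.

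**Lemma 3.3.** *Let $f$ be holomorphic and vector-valued on $\{|\operatorname{Im}\zeta|<r/3\}\subset\mathbb C^n$, with $|f|\le1$. There is an entire $f^\flat$ with $|f^\flat|\le Ce^{|\operatorname{Im}\zeta|/20}$ everywhere and $|f-f^\flat|\le Ce^{-cr}$ for $|\operatorname{Im}\zeta|\le r/6$.*

*Proof.* Take $f^\flat=f*\psi$, where $\hat\psi\in C_c^\infty(\{|\omega|<1/20\})$ equals $1$ near $0$. The growth bound is the Paley–Wiener estimate. Split $1-\hat\psi$ into dyadic pieces supported in narrow cones. For a piece with $|\omega|\sim2^j$, shift the contour by an imaginary vector of length $r/12$ along the axis of the cone. This bounds its contribution by $Ce^{-cr2^j}$. Sum over the pieces. ∎

For a matrix function $a$, write $a_\alpha=\bar L^\alpha a/\alpha!$.

**Lemma 3.4.** *Suppose $\nu^*\nu=I$ and $\|\nu\|_r\le2$. Let $\rho=\rho^*$ be scalar with $\|\rho-1\|_r\le1/R$. Then there is $a=\nu b$, with $\|b-I\|_{r/2}\le2R^{-1/6}$, such that on $\mathbb H$*
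$$\Big|\sum_{|\alpha|\le D}a_\alpha\Theta^\alpha\Big|^2=\rho+O(R^{-D/6}).$$

*Proof.* Let $\mathcal E(a)=\frac12(S+S^*)$, where
$$S=\sum_{(\alpha,\beta)\ne(0,0)}T_{\alpha\beta}\big((a_\beta)^*a_\alpha\big),\qquad |\alpha|,|\beta|\le D.$$
Put $r_j=r\big(1-\frac j{2D+2}\big)$ for $0\le j\le D+1$. Cauchy's estimates give $\|a_\alpha\|_{r_{j+1}}\le(CD/r)^{|\alpha|}\|a\|_{r_j}$. Every term of $\mathcal E$ contains a derivative, and $Q^C/r\le R^{-1/6}$. Hence
$$\|\mathcal E(\nu b)-\mathcal E(\nu b')\|_{r_{j+1}}\le R^{-1/6}\|b-b'\|_{r_j}\qquad\text{if }\|b\|_{r_j},\|b'\|_{r_j}\le2.$$

Set $b_0=I$ and $b_{j+1}=(\rho I-\mathcal E(\nu b_j))^{1/2}$. The square root is given by the binomial series and is $1$-Lipschitz near $I$. By induction,
$$b_j^*=b_j,\qquad\|b_j-I\|_{r_j}\le2R^{-1/6},\qquad\|b_{j+1}-b_j\|_{r_{j+1}}\le2R^{-(j+1)/6}.$$
For $a=\nu b_D$ we get
$$a^*a+\mathcal E(a)-\rho I=b_D^2-b_{D+1}^2=O(R^{-D/6}).$$
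By Lemma 3.1, after taking real parts,
$$\Big|\sum a_\alpha\Theta^\alpha\Big|^2=\Theta^*(a^*a+\mathcal E(a))\Theta+O(e^{-Q/30})=\rho+O(R^{-D/6}).\qquad∎$$

### 3.4 The iteration

**Proposition 3.5.** *There are entire maps $u_q:\mathbb C^n\to\mathbb C^N$ and isometries $\nu_q(X):\mathbb C^{Q^d}\to\mathbb C^N$, for $q\ge0$ and $X\in\mathbb H$, with the following properties. Put $F_q=\sum_{j=0}^q\epsilon^j\,u_j\circ\delta_{R^j}$ and $F_{-1}=0$.*

* **(a)** $|u_q|\le Q^de^{-h+|h|/6}$ *on* $\mathbb C^n$.
* **(b)** $|u_q-\nu_q(X)\Theta|\le R^{-1/7}e^{-h}$ *on* $g_X(\{|z|,|w|\le Q\})$, *for each* $X\in\mathbb H$.
* **(c)** $(JF_{q-1})^*(\nu_q\circ\delta_{R^q})=0$ *on* $\mathbb H$.
* **(d)** $1-F_q^*F_q=\epsilon^{2q+2}\rho_q\circ\delta_{R^q}$, *where* $\|\rho_q-1\|_1\le\epsilon$.

*Proof.* Assume the statement for all indices less than $q$. Put $\rho_{-1}=1$ and
$$\rho=\rho_{q-1}\circ\delta_{1/R}-\epsilon^2,\qquad H=\epsilon^{-q}F_{q-1}\circ\delta_{R^{-q}}=\sum_{j=1}^qR^{j\sigma}u_{q-j}\circ\delta_{R^{-j}}.$$
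Then $\|\rho-1\|_r\le1/R$. Property (d) for $u=u_q$ amounts to
$$\|u^*u+H^*u+u^*H-\rho\|_1\le\epsilon^3.\tag{3.5}$$

**Step 1: the normalized jet of $H$ is admissible.** For $X\in\mathbb H_{1/Q}$ and $|\eta|^2\le Q$, direct computation gives $h(Z(X\bar\gamma(\eta)))=-|\eta|^2+O(1)$. Apply Cauchy's estimates on the torus $|\eta_l|^2=\max(\alpha_l,1)/2$, together with Stirling's formula. From (b) we obtain, for $j<q$,
$$\|Ju_j\|_{1/Q}\le Q^C,\qquad\|Ju_j-\nu_jJ\Theta\|_0\le Q^CR^{-1/7}.\tag{3.6}$$
From (a) and Cauchy's estimates on the unit polydisc,
$$\|u_j\|_\ell\le Q^de^{C\ell^2},\qquad\|Ju_j\|_\ell\le e^{Q/2+C\ell^2}.\tag{3.7}$$

Let $q\ge1$. Then
$$L^\alpha H=\sum_{j=1}^qR^{j(\sigma-|\alpha|)}(L^\alpha u_{q-j})\circ\delta_{R^{-j}}.$$
Divide column $\alpha$ of $JH$ by the largest of the coefficients $R^{j(\sigma-|\alpha|)}$, and call the resulting matrix $\mathcal J$. Since $\sigma\in\mathbb Z+\frac12$, the other normalized coefficients sum to at most $2R^{-1/2}$. The two upper bounds in the definition of admissibility follow from (3.6) and (3.7).

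On $\mathbb H$, up to errors $Q^CR^{-1/7}$:

* the columns of $\mathcal J$ with $|\alpha|<\sigma$ are those of $(\nu_0J\Theta)\circ\delta_{R^{-q}}$;
* the columns with $|\alpha|>\sigma$ are those of $(\nu_{q-1}J\Theta)\circ\delta_{1/R}$.

By Lemma 3.1 each family is almost orthonormal, and so is their union if $q=1$. If $q\ge2$, the columns of $JF_{q-2}$ with $|\alpha|<\sigma$ agree with those of $Ju_0$ up to $O(R^{-1/2})$. Property (c) for $q-1$ then shows that the two families are orthogonal up to $Q^CR^{-1/7}$. Thus $\mathcal J$ is admissible.

Let $\nu_q=\nu$ be given by Lemma 3.2. Then (c) holds. For $q=0$, take instead any constant isometry $\nu$, and put $\Delta=1$, $\mathcal P=I$. In both cases let $a$ be given by Lemma 3.4. Note that $\mathcal Pa=\Delta a$.

**Step 2: definition of $u$.** For $Z=(z,w)$ and $p\in\kappa\mathbb Z^d$, let
$$X_p(Z)=(z-ip,\ p,\ w-ip^2/2).$$
This is the unique complex point over $Z$ with $y=p$. It depends holomorphically on $Z$, and $X_p(Z(X))=X\gamma(p-y)$.

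Write $X_p(Z)=(0,p,0)(x',0,t')$. Then $(x',t')$ are affine holomorphic coordinates on $\mathbb C^n$, with
$$\operatorname{Im}x'=\operatorname{Im}z-p,\qquad \operatorname{Im}t'=h+\tfrac12|\operatorname{Im}z-p|^2.$$
Put
$$s_p=|\operatorname{Im}x'|^2+|\operatorname{Im}t'|\le|h|+\tfrac32|\operatorname{Im}z-p|^2.$$
We have $X_p(Z)\in\mathbb H_\ell$ whenever $\ell^2>s_p$.

Apply Lemma 3.3 in the coordinates $(x',t')$ to the bounded function $f_p=(a/\Delta)(X_p(Z))\,v_p$. Define the entire map
$$\hat a_p(Z)=\mathcal P(X_p(Z))\,f_p^\flat(Z).$$
In (3.4) we have $Q^C\le R^{1/100}$, which is much smaller than $\sqrt r$. Treating the regions $s_p\le\sqrt r$ and $s_p\ge\sqrt r$ separately, we get
$$|\hat a_p-a(X_p)v_p|\le e^{-Q}\ \text{ where }s_p\le\sqrt r,\qquad|\hat a_p|\le Ce^{s_p/6}\ \text{ everywhere}.\tag{3.8}$$
The factor $\mathcal P$ gives the exact identities
$$(\bar L^\alpha H^*)(X_p(Z))\,\hat a_p(Z)=0\qquad(|\alpha|\le D,\ Z\in\mathbb C^n).\tag{3.9}$$
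Exactness matters, because $H$ is not bounded uniformly in $q$. Set
$$u=u_q=(\pi Q)^{-d/4}\sum_p\hat a_pe_p.$$
By (3.8),
$$|\hat a_pe_p|\le C\exp\big(-h+|h|/6-|\operatorname{Im}z-p|^2/4\big).\tag{3.10}$$
So $u$ is entire and satisfies (a).

To prove (b), let $X=(x,y,t)\in\mathbb H$ and $Z\in g_X(\{|z|,|w|\le Q\})$. The terms with $|p-y|>Q^2$ contribute $O(e^{-Q-h})$ to both $u$ and $\Theta$. For the other terms, $X_p(Z)\in XB_{2Q^2}$ and $s_p\le\sqrt r$. Hence $\hat a_p(Z)=\nu(X)v_p+O(R^{-1/6})$, by (3.1), (3.8) and Lemma 3.4. Summing gives (b).

**Step 3: the quadratic term.** Let $X\in\mathbb H$. For $|p-y|\le Q$,
$$a(X\gamma(p-y))=\sum_{|\alpha|\le D}a_\alpha(X)(p-y)^\alpha+O\big((4Q/r)^{D+1}\big).$$
The terms with $|p-y|>Q$ contribute $O(e^{-Q})$ to both $u$ and $\sum a_\alpha\Theta^\alpha$. So $u=\sum a_\alpha\Theta^\alpha+O(R^{-D/6})$ on $\mathbb H$. By Lemma 3.4,
$$\|u^*u-\rho\|_0\le CR^{-D/6}.\tag{3.11}$$

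**Step 4: the linear term.** Let $X\in\mathbb H_2$, $Z=Z(X)$ and $\eta=p-y$. By (3.9), the function
$$\varphi(\tau)=H^*\big(X\gamma((1-\tau)\eta)\big)\,\hat a_p(Z)$$
vanishes to order $D+1$ at $\tau=0$. Its value at $\tau=1$ is $H^*(X)\hat a_p(Z)$.

We estimate $\varphi^{(D+1)}$ on $[0,1]$ term by term. For the $j$-th summand of $H$, use (3.7) and Cauchy's estimate on discs of radius $R^j/|\eta|$. Taylor's formula then gives
$$|H^*(X)\hat a_p(Z)|\le CQ^d\,|\hat a_p(Z)|\,e^{C|\eta|^2/R^2}\sum_{j\ge1}R^{j\sigma}\big(|\eta|R^{-j}\big)^{D+1}.$$
By (3.10), $|\hat a_pe_p|\le Ce^{-|\eta|^2/5}$ at $Z$. Summing over $p$,
$$\|H^*u\|_2\le Q^{C+D}R^{\sigma-D-1}\le R^{-D/6}.\tag{3.12}$$

By (3.11), (3.12) and (a), the function in (3.5) is $O(R^{-D/6})$ on $\mathbb H$ and at most $Q^C$ on $\mathbb H_2$. By (3.2) it is at most $R^{-\vartheta D/7}\le\epsilon^3$ on $\mathbb H_1$. This proves (d). ∎

### 3.5 The limit map

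Given $k\ge2$, choose $Q\le C_nk\log k$ so that $\sigma>2k$. Let
$$F=\sum_{q\ge0}R^{-q\sigma}u_q\circ\delta_{R^q}\quad\text{on }\{h\ge0\}.$$
By (a) and Cauchy's estimates, the derivatives of order $j$ of $u_q\circ\delta_{R^q}\circ g_X$ at the points $(0,is)$, $s\ge0$, are at most $C_{Q,j}R^{2qj}$. So $F$ is holomorphic on $\{h>0\}$ and $C^k$ on $\{h\ge0\}$, with
$$|\partial^jF|\le C_k(1+|z|)^j\qquad(j\le k).\tag{3.13}$$
By (d), $|F|=1$ on $\{h=0\}$.

Next we show that $F$ is not $C^D$ near any boundary point. Fix $X\in\mathbb H$ and let $Z_q=g_X(0,iR^{-2q})$. Then
$$\partial_w^DF(Z_q)=\sum_jR^{j(2D-\sigma)}(\partial_w^Du_j)(\delta_{R^j}Z_q),\qquad h(\delta_{R^j}Z_q)=R^{2(j-q)}.$$
For $j\le q$, use (b), the identity $\partial_w\Theta=i\Theta$, and Cauchy's estimate on a circle of radius $D$. They give $\frac14\le|\partial_w^Du_j|\le2$ at these points. For $j>q$, (a) gives
$$|\partial_w^Du_j|\le CQ^dD!\exp\big(-\tfrac56R^{2(j-q)}\big).$$
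So the term $j=q$ dominates, and $|\partial_w^DF(Z_q)|\ge\frac18R^{q(2D-\sigma)}\to\infty$.

### 3.6 Transfer to the ball

For $\zeta=(\zeta',\zeta_n)$ define $\Psi(\zeta)=(z,w)$ by
$$z=\frac{2\zeta'}{1-\zeta_n},\qquad w=i\,\frac{1+\zeta_n}{1-\zeta_n}-\frac{iz^2}4.$$
Then $h\circ\Psi=(1-|\zeta|^2)/|1-\zeta_n|^2$, and $\Psi$ maps $\mathbb B^n$ biholomorphically onto $\{h>0\}$. By (3.13), the derivatives of $F\circ\Psi$ of order $j\le k$ are $O(|1-\zeta_n|^{-4j})$. Put $K=4k+1$ and $g(\lambda)=\frac12\big(\frac{1-\lambda}2\big)^K$. Then $g(\zeta_n)\,F\circ\Psi$ is $C^k$ on $\overline{\mathbb B^n}$.

We complete this to a sphere map by adding polynomial components, as is familiar from D'Angelo's work. By the Fejér–Riesz theorem there is a polynomial $g_0$ of degree at most $K$ with $|g|^2+|g_0|^2=1$ on the unit circle. The Pick kernel
$$\frac{1-g(\lambda)\overline{g(\mu)}-g_0(\lambda)\overline{g_0(\mu)}}{1-\lambda\bar\mu}$$
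is positive semidefinite. It is also a polynomial of degree less than $K$ in each of $\lambda$ and $\bar\mu$. So it equals $\sum_{j=1}^Kg_j(\lambda)\overline{g_j(\mu)}$ for some polynomials $g_j$.

On the sphere, $1-|\zeta_n|^2=|\zeta'|^2$. Hence the map
$$\zeta\mapsto\tfrac1{\sqrt2}\big(\zeta,\ g(\zeta_n)F(\Psi(\zeta)),\ g_0(\zeta_n),\ g_1(\zeta_n)\zeta',\dots,g_K(\zeta_n)\zeta'\big)$$
has norm $1$ there. It is a proper holomorphic embedding into the ball of dimension
$$n+C_1Q^d+1+dK\le C_n(k\log k)^d.$$
It is $C^k$ on the closed ball, and by §3.5 it is nowhere $C^D$ up to the boundary. Theorem B is proved. ∎

## 4. Proof of Theorem C

Since we do not track the dimension here, constant vectors can replace the moving frames of Section 3.

Put $M=\partial\Omega$, $\sigma=2k+1$ and $D=2\sigma+1$. We will choose $R$ large, then $\kappa$ small, then $K$ large, all depending only on $n$ and $k$. Finally we choose $r_0$ small, depending also on $\Omega$.

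### 4.1 Peak functions and scaling

Fix a strictly plurisubharmonic defining function $\varrho$. For $p\in M$ let $P_p$ be the Levi polynomial, normalized by $P_p(p)=0$ and
$$\varrho(Z)=-\operatorname{Re}P_p(Z)+\sum\varrho_{j\bar l}(p)(Z-p)_j\overline{(Z-p)_l}+O(|Z-p|^3).$$

We use the standard peak functions $\Phi_p$. They are holomorphic on a fixed neighborhood of $\overline\Omega$. Uniformly in $p$, they satisfy $\operatorname{Re}\Phi_p\ge0$ on $\overline\Omega$ and $\Phi_p=P_p+O(P_p^2)$ near $p$, and $|\Phi_p|$ is bounded below on $\overline\Omega$ away from $p$. To construct them, patch $P_p$ with $|Z-p|^2$ by a cutoff to get $\tilde P_p$. Solve $\bar\partial v_p=\bar\partial(1/\tilde P_p)$, with the right side set to zero near $p$, with uniform bounds on a slightly larger domain. Then put $1/\Phi_p=1/\tilde P_p-v_p+C$ with $C$ large.

Let $\operatorname{dist}$ be the Carnot–Carathéodory distance on $M$ defined by the Levi form of $\varrho$, and let $\mu$ be the contact volume.

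At $x\in M$ take local coordinates $(z,w)$ as follows. Put $w=iP_x$. Let $z$ be the projection of $Z-x$ onto the complex tangent space, expressed in a Levi-orthonormal basis. Let $U(x,r)=\{|z|<r,\ |w|<r^2\}$ in this chart. For a function $g$ on $M$, let $\|g\|_r$ be the supremum over $x$ of its $C^D$ norm on $\{|z|\le r,\ |\operatorname{Re}w|\le r^2\}$, computed in the variables $(z/r,\operatorname{Re}w/r^2)$.

In the rescaled coordinates $(z/r,w/r^2)$, the function $\varrho/r^2$ converges to $|z|^2-\operatorname{Im}w$ in $C^\infty_{\rm loc}$ as $r\to0$, uniformly in $x$. Accordingly, $\operatorname{dist}/r$ and $\mu/r^{2n}$ converge to the distance and Haar measure of the Heisenberg group, and $\Phi_p/r^2$ converges to
$$-i(w-w_p)-2\bar z_p\cdot(z-z_p).$$
The real part of this limit is $\operatorname{Im}w-|z|^2+|z-z_p|^2$.

Put $\phi_p=c\,(10+\Phi_p/r^2)^{-D-n-1}$ and $\lambda=1+\operatorname{dist}(p,x)/r$. Rescaling at the scale $\lambda r$ shows that, when $\lambda r$ is small,
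$$U(x,2r)\subset U(p,C\lambda r),\qquad|\phi_p|\le C\lambda^{-2D-2n-2}\ \text{ on }U(x,2r).\tag{4.1}$$
Similarly, small balls of radius $s$ have measure comparable to $s^{2n}$.

The constants here come from the Heisenberg group, so they depend only on $n$ and $k$. For $p$ outside a fixed small neighborhood of $x$, the bound on $\phi_p$ and estimate (4.4) below hold with constants depending on $\Omega$. Such $p$ contribute $o(1)$ as $r\to0$ to every sum and integral below. Thus, for $r\le r_0$, the constants $C$ below depend only on $n,k$, and $C_\kappa$ depends also on $\kappa$.

Define
$$Sg=r^{-2n}\int_M|\phi_p|^2g(p)\,d\mu(p).$$
In rescaled coordinates, $S$ converges to a convolution operator $S_0$ on the Heisenberg group. Choose the constant $c$ in $\phi_p$ so that $S_01=1$. Then $I-S_0$ strictly lowers the weighted degree of polynomials of weighted degree less than $D$, where $\operatorname{Re}w$ has weight $2$.

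### 4.2 The iteration

Let $r_q=r_0R^{-q}$. We construct holomorphic maps $u_q$ on $\Omega\cup\bigcup_xU(x,2r_q)$, with values in $\mathbb C^N$ and $|u_q|\le C_0(n,k)$. We require that $F_q=\sum_{j\le q}R^{-j\sigma}u_j$ satisfy, on $M$,
$$1-\eta^2|Z|^2-|F_{q-1}|^2=R^{-2q\sigma}g_q,\qquad\|g_q-1\|_{Rr_q}\le\tfrac14.\tag{4.2}$$
For $q=0$ this holds with $F_{-1}=0$ and a small $\eta>0$.

Assume (4.2) for $q$. Put $r=r_q$, $g=g_q-R^{-2\sigma}$ and $H=R^{q\sigma}F_{q-1}$. To obtain (4.2) for $q+1$, we need $u=u_q$ with
$$\big\||u|^2+2\operatorname{Re}\langle u,H\rangle-g\big\|_r\le\tfrac14R^{-2\sigma}.\tag{4.3}$$

**Taylor polynomials of $H$.** Let $T_pH$ be the Taylor polynomial of $H$ of weighted degree $2D$ in the coordinates at $p$. The term $u_{q-j}$ is bounded by $C_0$ on both $U(p,2R^jr)$ and $U(x,2r)$. So its Taylor remainder on $U(x,2r)$ is $O((\lambda R^{-j})^{2D+1})$. If $C\lambda\le R^j$, this follows from Cauchy's estimates and (4.1). Otherwise, bound the function and the polynomial separately. Multiplying by $R^{j\sigma}$ and summing over $j\ge1$ gives
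$$|H-T_pH|\le C\lambda^{2D+1}\quad\text{on }U(x,2r).\tag{4.4}$$

**Weights.** Let $b=\sum_{j<D}(I-S)^jg$, so that $Sb=g-(I-S)^Dg$.

By (4.2), in the rescaled coordinates at $x$, the function $g$ is a polynomial of weighted degree less than $D$ plus a remainder. The nonconstant coefficients of the polynomial are $O(1/R)$. The remainder is $O(R^{-D}\lambda^D)$ at $p$, and is $O(R^{-D})$ in $C^D$ on the unit box.

The operator $(I-S_0)^D$ annihilates the polynomial. By (4.1) and Cauchy's estimates, $S$ preserves the bound $O(\lambda^D)$, and sends functions with this bound to functions bounded in $C^D$ on the unit box. By dominated convergence, for $r_0$ small,
$$\|Sb-g\|_r\le CR^{-D},\qquad|b-g|\le C/R.\tag{4.5}$$
In particular $\frac12\le b\le2$.

Choose a maximal $\kappa r$-separated set $\mathcal N\subset M$, with Voronoi cells $M_p$. Put $b_p=r^{-2n}\int_{M_p}b\,d\mu$.

**Directions.** Choose unit vectors $\nu_p\in\mathbb C^N$ for $p\in\mathcal N$, one at a time. Whenever $p,p'\in\mathcal N$ and $\operatorname{dist}(p,p')\le Kr$, we require that:

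* $\nu_p$ is orthogonal to all coefficients of $T_{p'}H$;
* $\nu_p\perp\nu_{p'}$ if $p\ne p'$.

Each vector is subject to at most $C(K/\kappa)^{2n}$ linear conditions. We fix $N=N(n,k)$ larger than this number, and define
$$u=\sum_{p\in\mathcal N}\sqrt{b_p}\,\phi_p\nu_p.$$

**The quadratic term.** Fix $x\in M$. Write $u=u'+u''$, where $u'$ contains the terms with $\operatorname{dist}(p,x)\le Kr/2$. The vectors occurring in $u'$ are orthonormal. So on $U(x,2r)$,
$$|u'|^2=\sum\nolimits'b_p|\phi_p|^2\le C,\qquad|u''|\le C_\kappa/K.$$
The first bound uses only (4.1) and $b\le2$. It therefore determines $C_0$ without circularity, once $C_\kappa/K\le1$. The maximum principle extends the bound $|u|\le C_0$ to $\Omega$.

The sum $\sum b_p|\phi_p|^2$ is a Riemann sum for $Sb$, of mesh $\kappa$ in rescaled coordinates. With Cauchy's estimates, this gives
$$\big\||u|^2-Sb\big\|_r\le C\kappa+C_\kappa/K.\tag{4.6}$$

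**The linear term.** We have
$$\langle u'',H\rangle=\sum\nolimits''\sqrt{b_p}\,\phi_p\,\langle\nu_p,H-T_pH\rangle.$$
By (4.1), (4.4) and Cauchy's estimates, its rescaled derivatives of order at most $D$ on the unit box are at most $C_\kappa/K$.

Now let $y$ be a point of that box, and let $p'\in\mathcal N$ be within $\kappa r$ of $y$. By the choice of directions, $\langle u',H\rangle=\langle u',H-T_{p'}H\rangle$. The map $H-T_{p'}H$ is bounded by $C$ on $U(x,2r)$, and all its derivatives of order at most $D$ vanish at $p'$. So the rescaled derivatives of $\langle u',H\rangle$ of order at most $D$ are $O(\kappa)$ at $y$. Hence
$$\|\langle u,H\rangle\|_r\le C\kappa+C_\kappa/K.\tag{4.7}$$

By (4.5)–(4.7), the left side of (4.3) is at most $CR^{-D}+C\kappa+C_\kappa/K$. Since $D>2\sigma$, choosing $R$, $\kappa$ and $K$ in that order proves (4.3).

### 4.3 Conclusion

Each $u_q$ is bounded by $C_0$ on a Euclidean neighborhood of $\overline\Omega$ of width comparable to $r_q^2$. So $\|u_q\|_{C^k(\overline\Omega)}=O(R^{2kq})$. Since $\sigma>2k$, the maps $F_q$ converge in $C^k(\overline\Omega)$ to a map $F$ that is holomorphic in $\Omega$.

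By (4.2), the map $Z\mapsto(\eta Z,F(Z))$ sends $M$ into the unit sphere of $\mathbb C^{n+N}$. It is a $C^k$ embedding of $\overline\Omega$, and by the maximum principle it maps $\Omega$ properly into the ball. Theorem C is proved. ∎

## References

[D] A. Dor, Proper holomorphic maps between balls in one co-dimension, *Ark. Mat.* 28 (1990), 49–100.

[Fa] J. Faran, The nonimbeddability of real hypersurfaces in spheres, *Proc. Amer. Math. Soc.* 103 (1988), 902–904.

[F1] F. Forstnerič, Embedding strictly pseudoconvex domains into balls, *Trans. Amer. Math. Soc.* 295 (1986), 347–368.

[F2] F. Forstnerič, Extending proper holomorphic mappings of positive codimension, *Invent. Math.* 95 (1989), 31–62.

[Ha] M. Hakim, Applications holomorphes propres continues de domaines strictement pseudoconvexes de $\mathbb C^n$ dans la boule unité de $\mathbb C^{n+1}$, *Duke Math. J.* 60 (1990), 115–133.

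[HHL] H. Herrmann, C.-Y. Hsiao and B. Lamel, Approximation of pseudohermitian structures via embeddings into spheres, arXiv:2506.14033.

[H1] X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, *J. Differential Geom.* 51 (1999), 13–33.

[H2] X. Huang, On some problems in several complex variables and CR geometry, *AMS/IP Stud. Adv. Math.* 20 (2001), 383–396.

[HJX] X. Huang, S. Ji and D. Xu, Several results for holomorphic mappings from $\mathbb B^n$ into $\mathbb B^N$, *Contemp. Math.* 368 (2005), 267–292.

[K] A. Källén, Isometric embedding of a smooth compact manifold with a metric of low regularity, *Ark. Mat.* 16 (1978), 29–50.

[L] E. Løw, Embeddings and proper holomorphic maps of strictly pseudoconvex domains into polydiscs and balls, *Math. Z.* 190 (1985), 401–410.

[M] N. Mir, Analytic regularity of CR maps into spheres, *Math. Res. Lett.* 10 (2003), 447–457.

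[N] J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954), 383–396.

[SV] R. Shafikov and K. Verma, Extension of holomorphic maps between real hypersurfaces of different dimension, *Ann. Inst. Fourier* 57 (2007), 2063–2080; arXiv:math/0607328.

[S] B. Stensønes, Proper maps which are Lipschitz $\alpha$ up to the boundary, *J. Geom. Anal.* 6 (1996), 317–339.
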